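\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Mb}{\overline{M}}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{An effective $p$-adic Varchenko--Khovanskii theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The infinitesimal Hilbert sixteenth problem asks for a bound, in terms of degrees alone, on the number of real zeroes of an abelian integral. We solve the corresponding problem over a $p$-adic field $K$: the number of $K$-rational zeroes of an analytic solution of the Picard--Fuchs equation of a family of curves is bounded by a polynomial in the degrees. Nothing is assumed about $p$, the reduction of the family, or the position of its singular fibres.
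\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $H(x,y)$ be a real polynomial and $\omega$ a polynomial $1$-form, both of degree at most $n$. Integrating $\omega$ over the ovals of the curves $H=t$ gives a function of $t$, called an abelian integral. Arnold's infinitesimal version of Hilbert's sixteenth problem asks how many isolated zeroes this function can have. Varchenko \cite{Var} and Khovanskii \cite{Kho} proved that there is a bound depending only on $n$. The first explicit bound, which is doubly exponential, is due to Binyamini, Novikov and Yakovenko \cite{BNY}. The difficulty is that the bound must survive every degeneration of $H$, including collisions of its critical values.

An abelian integral satisfies a Picard--Fuchs equation. This equation is algebraic, so the same question can be asked about its $p$-adic solutions. Their zeroes are the points where the Hodge filtration is in special position with respect to a horizontal class, a kind of condition which is central to the work of Maulik--Poonen \cite{MP} and Lawrence--Venkatesh \cite{LV}.

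Explicit bounds for $p$-adic zeroes have been developed for \emph{unipotent} connections. Coleman \cite{Col} treated single integrals at primes of good reduction. Balakrishnan--Dogra \cite{BD} and Betts \cite{Bet} treated iterated integrals, and Stoll \cite{Sto} and Katz--Rabinoff--Zureick-Brown \cite{KRZ} treated single integrals with arbitrary reduction. For Gauss--Manin connections, subanalytic geometry \cite{DvdD} gives ineffective bounds on small discs, as long as the family stays in a compact set of non-degenerate parameters. We have not seen the $p$-adic form of Arnold's problem stated in print, and to our knowledge even the existence of a bound in terms of the degrees was unknown. We prove that a polynomial bound holds.

We first fix the data. Let $K$ be an extension of $\Q_p$ of degree $d$. Let $S\subset\PP^1_K$ be a reduced divisor of degree $s\geq3$ containing $\infty$, and let $U$ be its complement. Let $X\to U$ be a smooth proper family of geometrically connected curves of genus $g$. Let $Z\subset X$ be a divisor which is finite \'etale of degree $r\geq0$ over $U$, with $2g-2+r>0$. Let $(\HH,\nabla)$ be the first relative de Rham cohomology of $X-Z$, and let $\overline{\HH}$ be Deligne's extension to $\PP^1$, whose residues have eigenvalues in $[0,1)$. Let $\omega$ be a nonzero section of $\HH$ over $U$, having $D$ poles (with multiplicity) as a section of $\overline{\HH}$. Put
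\[
N=2g+r,\qquad w=ND+N^2s.
\]
The \emph{Picard--Fuchs operator} of $\omega$ is the monic operator
\[
L=\partial^m+a_{m-1}\partial^{m-1}+\dots+a_0,\qquad \partial=d/dt,\quad a_i\in K(t),
\]
of least order which annihilates $\omega$. We have $m\leq N$, and the local solutions of $L$ are the periods $\langle\gamma,\omega\rangle$, for $\gamma$ a horizontal section of $\HH^\vee$.

A \emph{domain with $h$ holes} is a set $\Omega=B_0-(B_1\cup\dots\cup B_h)$, where the $B_j$ are open or closed discs in the affine line over $\Cp$, with arbitrary centres and radii. We allow $B_0$ to be the whole line.

\begin{Theorem}\label{main}
Let $\Omega$ be a domain with $h$ holes, and let $I$ be a nonzero rigid analytic function on $\Omega-S$ with $L(I)=0$. Then the number of $K$-rational zeroes of $I$ is at most
\[
c_K\,N^{2d+2}(N^2+\log w)(w+h),
\]
where $c_K$ is an effectively computable constant depending only on $K$.
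\end{Theorem}

Multiplying $\omega$ by a polynomial in $t$ shows that the dependence on $D$ is optimal up to the logarithm. Some dependence on $K$ is unavoidable. On an ordinary residue disc of a modular curve, one period is a unit times the logarithm of the Serre--Tate parameter, and this has infinitely many zeroes over $\Cp$.

For the level curves of a polynomial, we obtain the following answer to the $p$-adic form of Arnold's problem.

\begin{Corollary}\label{plane}
Let $H,P_1,P_2\in K[x,y]$ have degree at most $n$, and suppose that the generic curve $H=t$ is geometrically irreducible. Let $L$ be the Picard--Fuchs operator of $P_1\,dx+P_2\,dy$ on this family. Then a nonzero analytic solution of $L$ on a domain with $h$ holes has at most
\[
c_K\,n^{4d+8}(n^6+h)
\]
zeroes in $K$. In particular, a solution on a disc or an annulus has $O_p(n^{18})$ zeroes in $\Q_p$ when $K=\Q_p$.
\end{Corollary}

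For example, one may take $H=y^2-F(x)$ for any nonconstant $F\in\Q_2[x]$. Here the critical values may be arbitrarily close together, and the fibres may need wildly ramified extensions to become stable. The irreducibility hypothesis only excludes composite polynomials $H=F(H_0)$, whose level curves are unions of those of $H_0$.

The proof starts from the theory of Newton polygons. For a Laurent series $y=\sum c_kz^k$ converging at radius $R$, put $|y|_R=\max|c_k|R^k$. We call $k$ a \emph{dominant exponent} at $R$ if it attains this maximum.

\begin{Proposition}\label{newton}
The dominant exponents of a nonzero Laurent series are nondecreasing in $R$. The number of zeroes with $|z|=R$ is the difference between the largest and smallest dominant exponents at $R$. For a power series, the number of zeroes with $|z|\leq R$ is the largest dominant exponent.
\end{Proposition}
\begin{proof}
See for instance \cite[Chapter 6]{Rob}.
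\end{proof}

As in \cite{BNY} and \cite{Sto}, we divide the line into a bounded number of compact pieces and a bounded number of annuli, which may be arbitrarily long. Section \ref{sec:count} reduces the theorem to two estimates. The first is a bound for the coefficients of $L$, and it controls the zeroes on any one compact piece or circle. It is proved in Section \ref{sec:coeff}. The second is a bound for the dominant exponents of $I$. Even an exponential bound is enough to show that only $m-1$ circles in the middle of an annulus can contain zeroes. We relate these exponents to Wronskians in Section \ref{sec:unip}, and we control the Wronskians in Section \ref{sec:general} by positivity on the moduli space of stable curves.

Throughout, $|p|=1/p$, vectors and matrices carry the maximum norm, and constants implied by $\ll$ depend only on $K$.

\section{Picard--Fuchs equations and stable reduction}\label{sec:prelim}

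For $1\leq k\leq m$, define the nonzero section
\[
\sigma_k=\omega\wedge\nabla_\partial\omega\wedge\dots\wedge\nabla_\partial^{k-1}\omega
\]
of $\bigwedge^k\HH$. Let $\Sigma\subset\Cp$ consist of the finite points of $S$ and the poles of the $a_i$.

\begin{Lemma}\label{poles}
Each $\sigma_k$ has at most $w$ poles as a section of $\bigwedge^k\overline{\HH}$, and $\#\Sigma\leq w$.
\end{Lemma}
\begin{proof}
The operator $\nabla_\partial$ raises the order of a pole by at most one at a finite point of $S$, and does not raise it at $\infty$. So $\sigma_k$ has at most $kD+\binom k2(s-1)$ poles.

The line subbundle generated by $\sigma_m$ is stable under $\nabla$ and has nonnegative residues. Its degree is therefore at most $0$, and $\sigma_m$ has no more zeroes than poles. By Cramer's rule $a_i\sigma_m$ is regular on $U$, so every pole of $a_i$ in $U$ is a zero of $\sigma_m$. Thus $\#\Sigma\leq mD+(\binom m2+1)(s-1)\leq w$.
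\end{proof}

Fix a prime $\ell\equiv1\pmod{4p}$, depending only on $p$, and put $Q=\ell^{N^2}$. We use the following facts about moduli of curves.
\begin{itemize}
\item Smooth curves of genus $g$ with $r$ ordered points and a basis of the $\ell$-torsion of the Jacobian have a fine moduli space over $\Z[1/\ell]$. It is open in a projective scheme $\Mb$ which is finite over the stack $\overline{\mathcal M}_{g,r}$. See \cite{Del} and \cite[2.24]{dJ}.
\item Let $f$ be the stable pointed curve over $\Mb$, and let $\mathcal K$ be its relative dualising sheaf twisted by the marked points. In every characteristic $\mathcal K$ is nef \cite[\S4]{Kee}, and the Deligne pairing $\kappa=\langle\mathcal K,\mathcal K\rangle$ is ample \cite{Cor}. The determinant of the Hodge bundle $\mathbb E$ is nef \cite[V.2]{FC}.
\item The sheaf $\HH_{\Mb}=R^1f_*[\mathcal O\to\mathcal K]$ is locally free. It has a filtration whose graded pieces are $\mathbb E$, a trivial bundle, and $\mathbb E^\vee$.
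\end{itemize}

The level structures and orderings of $Z$ form a finite \'etale cover of $U$. Let $\pi:C\to\PP^1$ be the smooth compactification of one of its components over $\Cp$. It is Galois, with group
\[
G\subset\GL_{2g}(\F_\ell)\times S_r\subset\GL_N(\F_\ell),
\]
so $\#G\leq Q$. There is a classifying map $C\to\Mb$. The pullback of $\HH_{\Mb}$ is the extension of $\pi^*\HH$ with nilpotent residues, and it contains $\pi^*\overline{\HH}$.

\begin{Lemma}\label{positivity}
\begin{enumerate}
\item We have $\deg_C\kappa\leq NQs$.
\item Let $\Gamma$ be a smooth projective curve mapping to $\Mb_{\overline{\F}_p}$. Every line subbundle of $\bigwedge^k\HH_{\Mb}|_\Gamma$ has degree at most $gk\deg_\Gamma\kappa$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Put $\chi_1=2g-2+r$ and $\chi_2=\#G\cdot(s-2)$. Take the minimal resolution of the stable family over $C$, with boundary the marked sections and the fibres over $\pi^{-1}(S)$. Its log canonical divisor is nef and big, with self-intersection $\deg_C\kappa+2\chi_1\chi_2$. The complement of the boundary has Euler characteristic $\chi_1\chi_2$. The logarithmic Bogomolov--Miyaoka--Yau inequality $\bar c_1^{\,2}\leq3\bar c_2$ \cite{Miy} gives $\deg_C\kappa\leq\chi_1\chi_2$.

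(2) There is nothing to prove if $g=0$. A line subbundle $\mathcal L\subset\mathbb E|_\Gamma$ gives a section of $\mathcal K\otimes f^*\mathcal L^{-1}$ which is nonzero on some component $X_0$ of the family over $\Gamma$. Intersect its divisor with the nef class $\mathcal K$. Since $\mathcal K$ has degree at least $1$ on the fibres of $X_0$, we get
\[
\deg\mathcal L\leq\mathcal K^2\cdot X_0\leq\deg_\Gamma\kappa.
\]
This holds for every $\Gamma$, so $\mathbb E^\vee\otimes\kappa$ is nef. In any characteristic, nefness is preserved by tensor products, quotients and extensions \cite{Bar}. As $\mathbb E=\bigwedge^{g-1}\mathbb E^\vee\otimes\det\mathbb E$, the bundle $\mathbb E\otimes\kappa^{g-1}$ is nef. Hence $\HH_{\Mb}^\vee\otimes\kappa^g$ is nef, and so is its $k$th exterior power.
\end{proof}

\subsection{The connection on a tube}
Let $W\subset\Cp$ be the ring of Witt vectors of $\overline{\F}_p$. A stable pointed curve over $\overline{\F}_p$ with $b$ nodes has universal deformation ring
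\[
\mathcal R=W[\![\tau_1,\dots,\tau_{3g-3+r}]\!],
\]
where $\tau_1,\dots,\tau_b$ smooth the nodes. The logarithmic de Rham cohomology of the universal deformation is a free $\mathcal R$-module, with an integrable connection having logarithmic poles along $\tau_1\cdots\tau_b=0$.

This module also has a horizontal Frobenius, semilinear for the lift $\varphi$ with $\varphi(\tau_i)=\tau_i^p$. In a basis $\mathbf e$, its matrix $\Phi$ and the matrix $p\Phi^{-1}$ both have entries in $\mathcal R$; see \cite[\S6]{Kat} and \cite[2.24]{HK}. The residues $E_1,\dots,E_b$ at the origin are commuting nilpotent matrices over $W$. So there is a unique formal matrix $Y$ over $W[1/p]$, with $Y(0)=1$, such that the connection matrix in the basis $\mathbf eY$ is $\sum_{i\leq b}E_i\,d\tau_i/\tau_i$. The next lemma is Dwork's trick.

\begin{Lemma}\label{dwork}
Let $0<\eta\leq1$. The matrices $Y$ and $Y^{-1}$ converge and have norm at most $p/\eta$ on the polydisc $|\tau_i|\leq p^{-\eta}$.
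\end{Lemma}
\begin{proof}
The matrix $Y^{-1}\Phi\,\varphi(Y)$ intertwines two constant nilpotent connections, so it is constant. Thus
\[
Y=\Phi\,\varphi(Y)\,\Phi(0)^{-1},\qquad Y^{-1}=\Phi(0)\,\varphi(Y^{-1})\,\Phi^{-1}.
\]
By induction on $j$, the coefficients of total degree less than $p^j$ have norm at most $p^j$. So those of degree $k\geq1$ have norm at most $pk$, and $kp^{-k\eta}\leq1/\eta$.
\end{proof}

The integral structure $\HH_{\Mb}$ defines a norm $\|\cdot\|_{\Mb}$ on $\pi^*\HH$ and its exterior powers, at each point of the Berkovich curve $C^{\rm an}$.

\begin{Lemma}\label{tube}
There is a set $V\subset C^{\rm an}$ of at most $NQs$ points with the following property. On any disc or annulus in $\pi^{-1}(U)^{\rm an}$ disjoint from $V$, the connection $\pi^*\HH$ is pulled back from a ring $\mathcal R$ as above. The pullback is along analytic functions $\tau_i$ with $|\tau_i|<1$, of which $\tau_1,\dots,\tau_b$ have no zeroes. The basis $\mathbf e$ is orthonormal for $\|\cdot\|_{\Mb}$.
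\end{Lemma}
\begin{proof}
Choose a semistable model of $C$ to which the map to $\Mb$ extends. Let $V$ correspond to the components of the special fibre which are not contracted. Each contributes at least $1$ to $\deg_C\kappa$, so Lemma \ref{positivity} bounds $\#V$.

A point outside $V$ reduces to a closed point of $\Mb_{\overline{\F}_p}$. Tubes of closed points are open, so a connected set avoiding $V$ maps into a single tube. The completed local ring of $\Mb_W$ at the corresponding point receives a map from the deformation ring, and this gives the $\tau_i$. The first $b$ of them do not vanish, because the fibres over $U$ are smooth.
\end{proof}

\subsection{Proof of Corollary \ref{plane}}
We deduce the corollary from Theorem \ref{main} by checking that $N,s,D\ll n^2$. Clearly $2g\leq(n-1)(n-2)$ and $r\leq n$.

The pencil $H=t$ on $\PP^2$ is resolved by at most $n^2$ blow-ups. It has no multiple fibre over a finite point $c$, since $H-c$ is not a perfect power. A count of Euler characteristics therefore shows that there are $O(n^2)$ singular fibres. The complement of the affine plane is a tree of smooth rational curves, and its horizontal components have total degree $r$. Their ramification points and mutual intersections account for $O(n)$ more values of $t$. So we may take $s\ll n^2$.

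To bound $D$ we embed $K$ in $\mathbb C$, and change coordinates so that $H$ is monic of degree $\deg H$ in $y$. The discriminant of $H-t$ with respect to $y$ has degree less than $n$ in $t$. Let $n_c$ be the order of vanishing at $t=c$ of its leading coefficient in $x$, so that $\sum_c n_c\leq n$. As $t\to c$ along a ray, the branch points of the projection to the $x$-line satisfy $|x|=O(|t-c|^{-n_c})$. Hence all cycles can be moved into a ball of radius $O(|t-c|^{-n_c})$.

By semialgebraic triviality, a horizontal family of cycles is then represented by a semialgebraic family of loops in these balls. By Crofton's formula the loops have length $O(|t-c|^{-n_c})$. So all periods are $O(|t-c|^{-(n+1)n_c})$, and $\omega$ has a pole of order at most $(n+1)n_c$ at $c$. At infinity the same argument applies with radius $O(|t|^n)$. Hence $D\leq2n(n+1)$.

We conclude that $w\ll n^6$, and the theorem applies if $2g-2+r>0$. Otherwise $\HH$ has rank at most one, so a nonzero solution can vanish only on $\Sigma$. Lemma \ref{poles}, whose proof does not use $2g-2+r>0$, then gives the result.\qed

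\section{Bounding the number of zeroes via coefficients and exponents}\label{sec:count}

In this section $L=\partial^m+\sum_{i<m}a_i\partial^i$ is any operator of order $m\geq1$ whose coefficients are rational functions, regular outside a nonempty finite set $\Sigma\subset\Cp$. We write $\delta(t)$ for the distance from $t$ to $\Sigma$.

\begin{Definition}
Let $\rho<1$ be a power of $p$. We say that $L$ is \emph{$\rho$-bounded} if
\[
|a_i(t)|\leq(\rho\,\delta(t))^{i-m}\qquad\text{for all $i<m$ and all $t\in\Cp-\Sigma$.}
\]
Let $\Lambda\geq1$. An analytic function $I$ has \emph{exponents bounded by $\Lambda$} if the following holds. Whenever $a\in K$ and $I$ is defined on the annulus $R/p<|t-a|<pR$, the dominant exponents at $R$ of its expansion in $t-a$ lie in $[-\Lambda,\Lambda]$.
\end{Definition}

\begin{Proposition}\label{count}
Let $L$ be $\rho$-bounded, and let $\Omega$ be a domain with $h$ holes. Let $I$ be a nonzero analytic solution of $L$ on $\Omega-\Sigma$, with exponents bounded by $\Lambda$. Then the number of $K$-rational zeroes of $I$ is
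\[
\ll m^2\rho^{-d}(\#\Sigma+h)\log(2\Lambda/\rho).
\]
\end{Proposition}

We count zeroes on one circle at a time and then count the circles, as Lenstra does for lacunary polynomials \cite{Len}. Enlarging $\Sigma$ preserves both hypotheses, so we add to it one point from each of $B_0,\dots,B_h$. A disc which avoids $\Sigma$ and meets $\Omega$ is then contained in $\Omega$.

The first lemma is a homogeneous variant of the estimate for `nice' operators in \cite[\S3]{BD}, on a smaller disc so as to include $p=2$.

\begin{Lemma}\label{nice}
Suppose that $y\neq0$ is analytic on the closed unit disc, and satisfies a monic equation of order $m$ whose coefficients are analytic and bounded by $1$ there. Then $y$ has at most $2(m-1)$ zeroes with $|z|\leq p^{-2}$.
\end{Lemma}
\begin{proof}
Write $y=\sum c_kz^k$, normalised so that $\max_{j<m}|y^{(j)}(0)|=1$. Differentiating the equation gives $|y^{(k)}(0)|\leq1$ for all $k$. Hence $|c_k|p^{-2k}\leq p^{-k}$. On the other hand $|c_j|p^{-2j}\geq p^{-2(m-1)}$ for some $j<m$. Now apply Proposition \ref{newton}.
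\end{proof}

By a \emph{shell} we mean a subset of a closed disc of some radius $R\in p^\Q$, on which $\delta\geq R$.

\begin{Lemma}\label{shell}
A shell contains at most $2m(p^2/\rho)^d$ of the $K$-rational zeroes of $I$.
\end{Lemma}
\begin{proof}
The closed disc of radius $\rho R$ about such a zero lies in $\Omega-\Sigma$. After rescaling it to the unit disc, Lemma \ref{nice} applies, so the concentric disc of radius $\rho R/p^2$ contains at most $2m$ zeroes. The $K$-points of a closed disc of radius $R$ lie in at most $(p^2/\rho)^d$ closed discs of this smaller radius.
\end{proof}

Put $M=m\lceil\log_p(2\Lambda/\rho)\rceil+1$.

\begin{Lemma}\label{middle}
Let $a\in K$ and $0\leq R_1<R_2\leq\infty$. Suppose that the annulus $R_1<|t-a|<R_2$ lies in $\Omega-\Sigma$. Then the zeroes of $I$ with $p^MR_1\leq|t-a|\leq p^{-M}R_2$ lie on at most $m-1$ circles about $a$.
\end{Lemma}
\begin{proof}
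Put $z=t-a$ and write $z^mL=\sum_{i\leq m}b_i(z)z^i\partial^i$, with $b_m=1$. On the annulus $\delta(t)\geq|z|$, so $|b_i|\leq\rho^{-m}$. Let $b_{i,0}$ be the constant term of the Laurent series of $b_i$. For $R$ in the stated range, Cauchy's estimates give $|b_i-b_{i,0}|_R\leq\rho^{-m}p^{-M}$.

Define the monic polynomial
\[
\chi(k)=\sum_{i\leq m}b_{i,0}\,k(k-1)\cdots(k-i+1).
\]
Since $L(I)=0$, we have $|\chi(z\partial)I|_R\leq\rho^{-m}p^{-M}|I|_R$. So a dominant exponent $k$ at $R$ satisfies $|\chi(k)|\leq\rho^{-m}p^{-M}$. It therefore lies within distance $\rho^{-1}p^{-M/m}<1/(2\Lambda)$ of a root of $\chi$.

Distinct integers in $[-\Lambda,\Lambda]$ are at $p$-adic distance at least $1/(2\Lambda)$. Hence at most $m$ integers occur as dominant exponents in the whole range. The lemma follows from Proposition \ref{newton}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
The tree spanned by $\Sigma\cup\{\infty\}$ decomposes $\Cp-\Sigma$ into fewer than $\#\Sigma$ shells, one for each branch point, and fewer than $2\#\Sigma$ open annuli, one for each edge. Let $A$ be one of the annuli, with centre $a_0$. Each $B_j$ contains a point of $\Sigma$, so if it meets $A$ then it contains $a_0$. Thus $A\cap\Omega$ is a union of circles about $a_0$, whose radii form an interval. Each nonempty circle is a shell.

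Let $a$ be a point of $K$ nearest to $a_0$. Circles of radius less than $|a-a_0|$ have no $K$-points, and those of larger radius are also circles about $a$. After setting aside at most three circles, we may therefore replace $A\cap\Omega$ by an annulus as in Lemma \ref{middle}. At most $2dM$ circles outside its middle range contain $K$-points. So all the $K$-rational zeroes lie in $O(M\#\Sigma)$ shells or among the $h+1$ added points, and we conclude by Lemma \ref{shell}.
\end{proof}

\subsection{Example: a hypergeometric equation}
Lemma \ref{middle} fails without the bound on exponents. For $\lambda\in\Z_p\cap\Q$ not a nonnegative integer, the series $y=\sum_{k\geq0}t^k/(k-\lambda)$ converges for $|t|<1$ and is annihilated by $\partial\circ(1-t)(t\partial-\lambda)$. The associated monic operator is $1/p$-bounded, with $\Sigma=\{0,1\}$.

Given $n\geq1$, put $k_0=v_0=0$, and for $0\leq j<n$ put
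\[
k_{j+1}=k_j+p^{v_j},\qquad v_{j+1}=v_j+(2n-j)p^{v_j}.
\]
For $\lambda=k_n+p^{v_n}/(1-p)$, the points $(k_j,-v_j)$ are consecutive vertices of the Newton polygon of $y$. So $y$ has zeroes on each circle $|t|=p^{-i}$ with $n<i\leq2n$. Sections \ref{sec:unip} and \ref{sec:general} show that a cluster of singular fibres cannot behave like the singular point $0$ of this equation.

\section{Coefficients of Picard--Fuchs operators}\label{sec:coeff}

We return to the Picard--Fuchs operator $L$ and the set $\Sigma$ of Section \ref{sec:prelim}.

\begin{Proposition}\label{coeff}
The operator $L$ is $\rho$-bounded for some $\rho$ with $\rho^{-1}\ll N^2$.
\end{Proposition}

An \'etale cover of a disc splits on a smaller disc, whose radius depends only on the degree \cite{DR79,Lut}. The degree of $\pi$ may be exponentially large, so we use the structure of its Galois group instead. Put $j_0=\operatorname{ord}_p(\ell-1)+\lfloor\log_pN\rfloor$.

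\begin{Lemma}\label{split}
Consider a closed disc of radius $R\in p^\Q$. All but finitely many of its residue discs contain a closed disc of radius $p^{-1-2j_0}R$ over which $\pi$ has a section.
\end{Lemma}
\begin{proof}
Let $P$ be a Sylow $p$-subgroup of $G$. Since $\ell\equiv1\pmod{4p}$, we have $\operatorname{ord}_p(\ell^i-1)=\operatorname{ord}_p(\ell-1)+\operatorname{ord}_p(i)$. So the monomial matrices have index prime to $p$ in $\GL_N(\F_\ell)$, and $P$ embeds in $\F_\ell^\times\wr S_N$. A Sylow $p$-subgroup of $S_N$ is a product of iterated wreath products of at most $\log_pN$ copies of $\Z/p$. Hence $P$ has a subnormal series of length at most $j_0$ with elementary abelian quotients.

The map $C/P\to\PP^1$ has degree prime to $p$. So some point above the Gauss point of our disc has local degree prime to $p$, and the map is residually separable there. It follows that $C/P\to\PP^1$ has a section over all but finitely many residue discs. Take such a residue disc which avoids $S$, and a closed disc of radius $R/p$ inside it. Pulling back $C\to C/P$ along the section gives a $P$-torsor on this disc.

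A $\Z/p$-torsor on a closed disc has the form $y^p=u$, where $u$ is a unit with value $1$ at the centre. On dividing the radius by $p^2$ we get $|u-1|<p^{-2}\leq p^{-p/(p-1)}$, so the torsor splits. The same shrinking therefore splits any torsor under an elementary abelian $p$-group. Applying this $j_0$ times splits the $P$-torsor.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coeff}]
Put $\rho=p^{-3-2j_0}$, so that $\rho^{-1}\ll N^2$. Let $t_0\notin\Sigma$, and let $B$ be a closed disc about $t_0$ of radius $R<\delta(t_0)$, with $R\in p^\Q$. Choose a residue disc of $B$ as in Lemma \ref{split} which avoids $\pi(V)$ and the zeroes of all the nonzero $a_i$. On this residue disc each $|a_i|$ is constant, and equal to its maximum on $B$.

Put $R'=p^{-1-2j_0}R$, and apply Lemma \ref{tube} to the image of the section. By Cauchy's estimates, $|\partial\tau_i|\leq1/R'$ for all $i$, and $|\partial\tau_i/\tau_i|\leq1/R'$ for $i\leq b$. So the matrix of $\nabla_\partial$ has norm at most $1/R'$. Horizontal sections of $\HH^\vee$ therefore converge for radii less than $p^{-1/(p-1)}R'$. In particular $L$ has $m$ independent solutions on a closed disc of radius $\rho R$.

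On that disc $L$ is a product of $m$ operators $\partial-u'/u$, where each $u$ is a quotient of Wronskians of solutions. For the Gauss norm, both $\partial$ and $u'/u$ have norm at most $1/(\rho R)$. Expanding the product gives $|a_i|\leq(\rho R)^{i-m}$ there, and hence on all of $B$. Now let $R$ tend to $\delta(t_0)$.
\end{proof}

\section{Exponents on annuli: unipotent case}\label{sec:unip}

Let $0<\eta\leq1$. Let $f=\sum_{a\in\Z}f_az^a$ be a nonzero column vector of $N$ functions, analytic on an open annulus containing $p^{-\eta}\leq|z|\leq p^\eta$. Let $E$ be a nilpotent $N\times N$ matrix over $\Cp$ of norm at most $1$. Put
\[
\theta=z\frac d{dz},\qquad\mathcal D=\theta+E,\qquad W_k=f\wedge\mathcal Df\wedge\dots\wedge\mathcal D^{k-1}f.
\]
A \emph{single-valued period} is a function $\gamma f$, where $\gamma$ is a constant row vector such that $\gamma E^jf=0$ for all $j\geq1$.

\begin{Proposition}\label{unip}
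Suppose that for each nonzero $W_k$, the function $\log_p\|W_k\|_R$ varies by at most $T$ on $p^{-\eta}\leq R\leq p^\eta$. Then there is an $R\notin p^\Q$ in this interval at which the dominant exponent of every nonzero single-valued period is $O((T+N^3)\eta^{-2})$.
\end{Proposition}

A period may be far smaller than $f$, so $\|f\|_R$ alone says nothing about its exponents. They are instead determined by the minors of the matrix of Laurent coefficients. We will compare these minors with the $W_k$, losing only a power of the unknown exponents. A large exponent causes exponential growth, so this loss can be absorbed.

We use the following theorem of Dwork and Robba \cite{DR80}; see also \cite[IV.3]{DGS}.

\begin{Theorem}[Dwork--Robba]\label{DR}
Let $y_1,\dots,y_k$ be linearly independent analytic functions on $|x|<1$. Define meromorphic functions $h_{\nu,i}$ by requiring that $y^{(\nu)}/\nu!=\sum_{i<k}h_{\nu,i}y^{(i)}$ for $y=y_1,\dots,y_k$. Then
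\[
|h_{\nu,i}|_\sigma\leq\max(1,\nu)^{k-1}\sigma^{i-\nu}\qquad(0<\sigma<1).
\]
\end{Theorem}

To isolate Laurent coefficients we average over $p$-power roots of unity, as in the theory of $p$-adic exponents \cite{CM,Dwo}. For a power $q$ of $p$, an integer $a$ and $0\leq j<N$, put
\begin{equation}\label{average}
F_{a,j}(z)=\frac1q\sum_{\zeta^q=1}\zeta^{-a}\bigl((\mathcal D-a)^jf\bigr)(\zeta z)
=\sum_{a'\equiv a\ (q)}(a'-a+E)^jf_{a'}z^{a'}.
\end{equation}

\begin{Lemma}\label{wedge}
For any $k\leq N$ pairs $(a_l,j_l)$ and any $R\in[p^{-\eta},p^\eta]$,
\[
\|F_{a_1,j_1}\wedge\dots\wedge F_{a_k,j_k}\|_R\leq(2pNq)^{3N^2}\|W_k\|_R.
\]
\end{Lemma}
\begin{proof}
By continuity we may assume that $R\in p^\Q$. It is then enough to bound the value at each point $z_0$ with $|z_0|=R$. For $|x|<1$ put $z=z_0(1+x)$, so that $\theta=(1+x)\,d/dx$, and define
\[
y(x)=\exp(E\log(1+x))f(z)=\sum_{\nu\geq0}y_\nu x^\nu.
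\]
Let $\sigma=p^{-1/(2q)}$. If $\zeta^q=1$ then $|\zeta-1|\leq\sigma^2$ and $\log\zeta=0$. Hence $((\mathcal D-a)^jf)(\zeta z_0)$ is the value of $(\theta-a)^jy$ at $x=\zeta-1$. It follows that
\begin{equation}\label{e1}
F_{a,j}(z_0)=\sum_\nu c_\nu y_\nu\qquad\text{with scalars }|c_\nu|\leq qp^N\sigma^{2\nu}.
\end{equation}

Apply Theorem \ref{DR} to each linearly independent set of $k$ coordinates of $y$; dependent sets give vanishing minors. We obtain
\begin{equation}\label{e2}
\|y_{\nu_1}\wedge\dots\wedge y_{\nu_k}\|\leq\|y\wedge y'\wedge\dots\wedge y^{(k-1)}\|_\sigma\prod_l\max(1,\nu_l)^{k-1}\sigma^{-\nu_l}.
\end{equation}
The Wronskian on the right is the image of $(1+x)^{-\binom k2}W_k(z)$ under $\bigwedge^k\exp(E\log(1+x))$. Since $|\log(1+x)|_\sigma\leq2q$, its norm is at most $(2pq)^{Nk}\|W_k\|_R$.

Finally, $\max(1,\nu)^{k-1}\sigma^\nu\leq(2qN)^N$ for all $\nu$. Combining \eqref{e1} and \eqref{e2} gives the lemma with the constant
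\[
\bigl(qp^N(2qN)^N(2pq)^N\bigr)^k\leq(2pNq)^{3N^2}.\qedhere
\]
\end{proof}

Let $\mathcal A$ be the matrix with $N$ rows whose columns are the vectors $E^jf_a$, indexed by $a\in\Z$ and $0\leq j<N$. Let $n$ be its rank. Put $\alpha_0=1$, and for $1\leq k\leq n$ put
\[
\alpha_k(R)=\max\|E^{j_1}f_{a_1}\wedge\dots\wedge E^{j_k}f_{a_k}\|\,R^{a_1+\dots+a_k}.
\]
The function $\phi_k(x)=\log_p\alpha_k(p^x)$ is convex and piecewise affine. Its slopes are integers, and it is affine near every irrational $x$.

\begin{Lemma}\label{pivot}
Let $x\in[-\eta,\eta]$ be irrational and let $R=p^x$. Put $e_k=\phi_k'(x)-\phi_{k-1}'(x)$, and let $e\geq1$ be such that $e_1,\dots,e_n\in[-e,e]$.
\begin{enumerate}
\item The dominant exponent at $R$ of a nonzero single-valued period is one of $e_1,\dots,e_n$.
\item For $1\leq k\leq n$, we have $\|W_k\|_R\leq\alpha_k(R)\leq(4p^2Ne)^{3N^2}\|W_k\|_R$.
\end{enumerate}
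\end{Lemma}
\begin{proof}
Define the \emph{size} of an entry in column $(a,j)$ to be its absolute value times $R^a$. Since $x$ is irrational, the size of a nonzero entry determines $a$.

Perform Gaussian elimination on $\mathcal A$, always choosing as pivot an entry of largest size in the remaining rows. The row operations lie in $\GL_N(\mathcal O_{\Cp})$, so they preserve the norms of all wedge products. We obtain $n$ nonzero rows, with pivots of sizes $u_1\geq\dots\geq u_n$. Each pivot has the largest size in its row, and the entries below it vanish. Therefore $\alpha_k(R)=u_1\cdots u_k$. Comparing classes modulo $p^\Q$ shows that the $k$th pivot is in a column of the form $(e_k,j_k)$.

(1) Consider a combination of these rows with coefficients $c_i$. Its largest entry has size $\max|c_i|u_i$, as one sees in the pivot column of the first $i$ attaining this maximum. For a single-valued period $\gamma f$, the largest entry of $\gamma\mathcal A$ has size $|\gamma f|_R$. So $|\gamma f|_R\in p^\Q R^{e_i}$ for some $i$.

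(2) The first inequality holds because $\mathcal D^if=\sum(a+E)^if_az^a$. For the second, let $q$ be the least power of $p$ exceeding $2e$. Apply the row operations to the matrix with columns $F_{e_1,j_1},\dots,F_{e_k,j_k}$, and keep the first $k$ rows.

By \eqref{average}, the $(i,l)$ entry has two parts. The first is $z^{e_l}$ times the entry of the reduced matrix in row $i$ and column $(e_l,j_l)$. The second is a sum of terms in $z^{a'}$, where $a'\equiv e_l\pmod q$ and $a'\neq e_l$. Our choice of $q$ forces $a'\neq e_i$, so the second part has norm less than $u_i$. The first parts form a triangular matrix, so the determinant has norm exactly $u_1\cdots u_k$. Now apply Lemma \ref{wedge}, noting that $q\leq2pe$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unip}]
In this proof, absolute values are the real ones. For irrational $x\in(-\eta,\eta)$, put
\[
\beta(x)=\max(1,|\phi_1'(x)|,\dots,|\phi_n'(x)|),\qquad\mu=\sup_x\beta(x)(\eta-|x|)^2.
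\]
The number $\mu$ is finite, and we claim that $\mu\ll T+N^3$. We may assume that $\mu>2$.

Choose $x$ with $\beta(x)\varepsilon^2\geq\mu/2$, where $\varepsilon=\eta-|x|\leq1$. Then $\beta(x)=|\phi_k'(x)|$ for some $k$, and $\beta\leq8\beta(x)$ within distance $\varepsilon/2$ of $x$. By convexity, one of the points $x'=x\pm\varepsilon/2$ satisfies
\[
\phi_k(x')-\phi_k(x)\geq\beta(x)\varepsilon/2.
\]
On the other hand, Lemma \ref{pivot}(2) with $e=16\beta(x)$, together with continuity, gives
\[
\phi_k(x')-\phi_k(x)\leq T+3N^2\log_p(64p^2N\beta(x)).
\]
Multiply by $4\varepsilon$, and use $\beta(x)\leq\mu/\varepsilon^2$ and $\varepsilon\log_p(\varepsilon^{-2})\leq2$. We obtain
\[
\mu\leq4T+12N^2\bigl(2+\log_p(64p^2N\mu)\bigr),
\]
which proves the claim. For any irrational $x$ with $|x|\leq\eta/2$ we now have $|e_k|\leq8\mu/\eta^2$ for all $k$. The proposition follows from Lemma \ref{pivot}(1).
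\end{proof}

\section{Exponents on annuli: general case}\label{sec:general}

We now apply the previous section on a very thin annulus in $C$. Call a positive quantity \emph{moderate} if it is at most $(Qw)^c$, for a constant $c$ depending only on $K$.

\begin{Proposition}\label{exponents}
There is a moderate $\Lambda$ with the following property. Let $a\in K$, and let $I$ be a nonzero analytic solution of $L$ on an annulus $R_0<|t-a|<pR_0$ disjoint from $S$. Then at some radius in $(R_0,pR_0)$, the function $I$ has a dominant exponent in $[-\Lambda,\Lambda]$.
\end{Proposition}

We use the standard theory of skeleta \cite{BPR}, with lengths measured by $\log_p$. The next lemma adapts to vector bundles the slope estimate for canonical forms in \cite{KRZ}.

\begin{Lemma}\label{slope}
On the skeleton of any semistable model of $C$, the function $\psi=\log_p\|\sigma_k\|_{\Mb}$ is piecewise affine, with slopes in $[-2NQw,2NQw]$.
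\end{Lemma}
\begin{proof}
We may enlarge the model. So we assume that it maps to $\Mb$, and that the line generated by $\sigma_k$ extends to a line subbundle $\mathcal L$ of $\bigwedge^k\HH_{\Mb}$. We also assume that the zeroes and poles of $\sigma_k$ specialise to smooth points.

The function $\psi$ is then affine on each edge. By the slope formula \cite[\S2]{KRZ}, the sum of its outgoing slopes at the vertex belonging to a component $\Gamma$ is
\[
\#\{\text{zeroes specialising to }\Gamma\}-\#\{\text{poles specialising to }\Gamma\}-\deg\mathcal L|_\Gamma.
\]
Given an edge with nonzero slope, choose a value which $\psi$ takes on this edge but not at any vertex. Sum the formula over the vertices where $\psi$ exceeds this value. Edges joining two such vertices contribute zero, and every other edge leaving them contributes a negative slope. By Lemmas \ref{poles} and \ref{positivity}, the absolute value of the given slope is at most
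\[
Qw+gk\deg_C\kappa\leq Qw+N^3Qs\leq2NQw.\qedhere
\]
\end{proof}

\begin{Lemma}\label{thin}
In the situation of Proposition \ref{exponents}, put $\eta=1/(24NQ^2s)$. Above the given annulus there is an annulus $A'=\{p^{-2\eta}<|z|<p^{2\eta}\}$ in $C^{\rm an}$, disjoint from $V$, on which
\[
|t-a|=p^u|z|^e.
\]
Here $e$ is an integer with $1\leq e\leq Q$, and $u$ is rational with moderate denominator.
\end{Lemma}
\begin{proof}
The minimal skeleton of $C$ marked by $\pi^{-1}(S\cup\{a\})$ has at most $Qs$ vertices. The function $\log_p|t-a|$ factors through the retraction to this skeleton and takes every real value. On each edge or ray it is affine, with integer slope in $[-Q,Q]$.

Remove from the interval $(\log_pR_0,\log_pR_0+1)$ the values of this function at the vertices and on $V$. What remains contains an open interval $J$ of length $1/(3NQs)$, and some edge or ray contains a segment mapping bijectively onto $J$. Choose $u$ in the middle half of $J$, with denominator $12NQs$. Let $A'$ be the inverse image, under the retraction, of the open segment of length $4\eta$ centred above $u$.
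\end{proof}

\begin{proof}[Proof of Proposition \ref{exponents}]
Take $A'$ as in Lemma \ref{thin}, and let $\tau_i$ be the functions on $A'$ given by Lemma \ref{tube}. Write $A''$ for the closed annulus $p^{-\eta}\leq|z|\leq p^\eta$.

We first bound $|\tau_i|$ away from $1$ on $A''$. By Proposition \ref{newton}, there is a point $z_0$ with $|z_0|=1$ and $t(z_0)=a+p^{-u}$. Its image in $\Mb$ is defined over an extension of $\Q_p$ of moderate degree $d'$, so $|\tau_i(z_0)|\leq p^{-1/d'}$. Since $|\tau_i|<1$ on $A'$, the nonconstant part of the Laurent series of $\tau_i$ is bounded by $p^{-\eta}$ on $A''$. Hence $|\tau_i|\leq p^{-\eta'}$ on $A''$, where $\eta'=\min(\eta,1/d')$.

Next we make the connection constant. For $i\leq b$, factor out the dominant term of the unit $\tau_i$, writing $\tau_i=c_iz^{k_i}u_i$. On $A''$ we have $|u_i-1|\leq p^{-\eta}$, and so $|\log u_i|\leq1/\eta$. In the basis
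\[
\mathbf e'=\mathbf e\,Y(\tau)\exp\Bigl(-\sum_{i\leq b}E_i\log u_i\Bigr)
\]
the connection matrix is $E\,dz/z$, where $E=\sum k_iE_i$ is nilpotent of norm at most $1$. By Lemma \ref{dwork}, the change of basis and its inverse are analytic on $A'$, and have norm at most $(p/\eta')^{N+1}$ on $A''$.

Write $\omega=\mathbf e'f$, and pad $f$ and $E$ with zeroes if $\HH$ has rank less than $N$. Then $W_k$ is the coordinate vector of $(\theta t)^{\binom k2}\sigma_k$ for $k\leq m$, and it vanishes for $k>m$. The dominant exponent of $t-a$ is $e$, and $1\leq e\leq Q$, so
\[
Q^{-1}|t-a|_R\leq|\theta t|_R\leq|t-a|_R.
\]
Together with Lemma \ref{slope} and the bound on the change of basis, this shows that each $\log_p\|W_k\|_R$ with $k\leq m$ varies by a moderate amount on $A''$.

It remains to see that $I\circ\pi$ is a single-valued period. Near a point $z_1\in A'$, the entries of $\exp(E\log(z/z_1))f$ span the solutions of $L$. So there is a constant row vector $\gamma$ with
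\[
I\circ\pi=\sum_j\gamma E^jf\cdot\log(z/z_1)^j/j!.
\]
The logarithm is transcendental over the meromorphic functions on $A'$, because $dz/z$ has no meromorphic primitive. Hence $I\circ\pi=\gamma f$, and $\gamma E^jf=0$ for $j\geq1$.

Proposition \ref{unip} now gives a radius $R\notin p^\Q$ at which the dominant exponent of $I\circ\pi$ has moderate size. This exponent is $e$ times the dominant exponent of $I$ at the radius $p^uR^e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $a\in K$ and that $I$ is defined on $R/p<|t-a|<pR$. Apply Proposition \ref{exponents} with $R_0=R/p$ and with $R_0=R$. Since dominant exponents are nondecreasing, those at $R$ lie in $[-\Lambda,\Lambda]$. So $I$ has exponents bounded by $\Lambda$, where
\[
\log\Lambda\ll\log(Qw)\ll N^2+\log w.
\]
By Proposition \ref{coeff}, $L$ is $\rho$-bounded with $\rho^{-1}\ll N^2$. By Lemma \ref{poles}, $\#\Sigma\leq w$. Proposition \ref{count} therefore shows that the number of $K$-rational zeroes of $I$ outside $\Sigma$ is
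\[
\ll N^{2d+2}(w+h)(N^2+\log w).
\]
At most $w$ further zeroes lie in $\Sigma$.
\end{proof}

\end{document}
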